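\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}[dummy]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ad}{Ad}
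\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ks}{ks}

\begin{document}

\title[Rho-invariants and locally flat surfaces]{Rho-invariants of arbitrary order and \\ locally flat surfaces of minimal genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rho-invariants obstruct topological cobordisms when the character has prime power order, and gauge theory removes this restriction for smooth cobordisms. We remove it for topological $4$-manifolds with $b^+=0$, using a finite-dimensional substitute for the instanton moduli space. As an application, we find the minimal genus of a locally flat surface in every class of non-negative square in a simply connected $4$-manifold with $b^+=1$, and in particular in every degree in $\CP$. We show that the corresponding formula fails, by an arbitrarily large amount, when $b^+$ is large. We also classify connected sums of lens spaces up to topological homology cobordism, and determine which of them embed in $S^4$.
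\end{abstract}
\maketitle

\section{Introduction}
Let $\alpha:\pi_1(Y)\to U(1)$ be a character of the fundamental group of a closed oriented $3$-manifold. Atiyah, Patodi and Singer \cite{APS2} associate with it a real number $\rho_\alpha(Y)$, the difference between the $\eta$-invariants of the twisted and the untwisted odd signature operators. If $\alpha$ extends over a compact oriented $4$-manifold $W$ with boundary $Y$, then
\begin{equation}\label{E:aps}
\rho_\alpha(Y)=\sign(W)-\sign_\alpha(W).
\end{equation}
For lens spaces these invariants are trigonometric sums. Casson and Gordon \cite{CG} evaluated them by counting lattice points, and Anvari \cite{Anvari} did the same for their equivariant analogues in order to find the instanton Floer gradings of torus knots.

Formula \eqref{E:aps} becomes an obstruction once one can bound $\sign_\alpha(W)$. If the order of $\alpha$ is a power of a prime $p$, the twisted Betti numbers of $W$ are bounded by its mod $p$ Betti numbers. This is the origin of the prime power hypothesis in the theorems of Rokhlin \cite{Rokhlin}, Hsiang and Szczarba \cite{HS}, Casson and Gordon \cite{CG}, and Gilmer \cite{Gilmer}. For other orders there is no such bound. Fintushel and Stern \cite{FS}, Mati\'c \cite{Matic} and Ruberman \cite{Ruberman} discovered that the twisted signature of a \emph{smooth} rational homology cobordism can be controlled nevertheless, because it enters the dimension of a moduli space of instantons. The analogous statement is false in higher dimensions, by Cappell and Ruberman \cite{CR}. Our first result says that in dimension four it does not depend on the smooth structure.

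From now on, $4$-manifolds are topological, compact, connected and oriented. Surfaces in them are closed, connected, oriented and locally flat.

\begin{thma}
Let $W$ be a $4$-manifold with connected boundary $Y$. Assume that $b^+(W)=0$ and that the image of the torsion subgroup of $H_1(Y)$ has finite odd index in $H_1(W)$. Let $\alpha$ be a character of $\pi_1(W)$ which is non-trivial on that image, and assume that $\dim H^1(Y;\bC_\beta)$ is the same for all characters $\beta$ of $\pi_1(Y)$ which agree with $\alpha$ on the torsion subgroup. Then
\[
\rho_\alpha(Y)\;\le\;1+b_1(Y)+\dim H^1(Y;\bC_\alpha).
\]
\end{thma}

The assumption on $\beta$ is vacuous for rational homology spheres. In particular, if $W$ is a $\bZ/2$-homology ball, then $|\rho_\alpha(Y)|\le 1+\dim H^1(Y;\bC_\alpha)$ for non-trivial characters of $\pi_1(W)$ of any order.

Our main application is to the minimal genus problem. Let $X$ be a closed simply connected $4$-manifold, and let $x=dy\in H_2(X)$ with $y$ primitive, $d\ge1$ and $x\cdot x\ge0$. Put $\varepsilon(x)=1$ if $x$ is characteristic and $(\sign X-x\cdot x)/8$ differs mod $2$ from the Kirby--Siebenmann invariant $\ks(X)$, and put $\varepsilon(x)=0$ otherwise. A surface is called \emph{simple} if its complement has abelian fundamental group. Lee and Wilczy\'nski \cite{LW90,LW93,LW97} proved that the least genus of a simple surface representing $x$ is
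\begin{equation}\label{E:gs}
g_s(x)=\max\bigl\{\lfloor d^2/4\rfloor\; y\cdot y-b^+(X),\ \varepsilon(x)\bigr\}.
\end{equation}
If $d$ is even or a prime power, the inequalities of \cite{Rokhlin,HS} show that no surface at all has smaller genus. To our knowledge the remaining case $d=15,21,33,\ldots$ has been open even in $\CP$. It turns out that the answer depends on $b^+(X)$.

\begin{thmb}
If $b^+(X)=1$, the minimal genus of a locally flat surface representing $x$ is $g_s(x)$. In particular, for every $d\ge2$ the minimal genus of a locally flat surface of degree $d$ in $\CP$ is $\lfloor d^2/4\rfloor-1$.
\end{thmb}

\begin{thmc}
Let $d>1$ be an odd integer which is not a prime power, and let $k\ge1$. There are a connected sum $X$ of copies of $\CP$ and $\CPb$ and a class $x\in H_2(X)$ of divisibility $d$ and positive square such that $g_s(x)=k$, while $x$ is represented by a locally flat sphere.
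\end{thmc}

Thus the prime power hypothesis in the inequality of Rokhlin and Hsiang--Szczarba cannot be removed in general, and simple surfaces do not always minimize genus. We do not find the least value of $b^+$ at which this happens.

Our last result concerns the problems for which the gauge-theoretic bounds were first developed. By a lens space we mean an oriented $L(p,q)$ with $p\ge2$.

\begin{thmd}
\textup{(1)} Two connected sums of lens spaces are topologically integral homology cobordant if and only if they are orientation-preservingly homeomorphic.

\textup{(2)} A connected sum of lens spaces has a locally flat embedding in $S^4$ if and only if it has the form $Z\,\#-Z$, where $Z$ is a connected sum of lens spaces of odd orders.
\end{thmd}

Gilmer and Livingston \cite{GL} studied these questions for a pair of lens spaces and answered them for prime power orders. In the smooth category, a pair of lens spaces of odd order was treated in \cite{FS}; for the general case see Greene \cite{Greene} and Donald \cite{Donald}.

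The proof of Theorem A follows the plan of \cite{FS,Matic,Ruberman}: a compact moduli space of positive dimension cannot contain an odd number of reducible points. The instantons in that argument have zero energy, so they are flat connections, and the only role of the anti-self-duality equation is to give the space of flat connections the right virtual dimension. We achieve the same on a finite simplicial complex by discarding a negative definite part of the flatness equation. This way of halving the equations is due to Borisov and Joyce \cite{BJ}, who used it for sheaves on Calabi--Yau four-folds. The proof of Theorem C is independent. It combines a theorem of Higman on nilpotent Lie rings, a positivity argument in the group $C^*$-algebra, and Freedman's sphere embedding theorem.

\section{Preliminaries}

\subsection{Signature formulas}
Formula \eqref{E:aps} holds for topological $W$. Indeed, $W$ becomes smoothable after taking the connected sum with a suitable closed simply connected manifold \cite[Section 8.6]{FQ}, and this does not change the right hand side. The $\rho$-invariant changes sign with the orientation and is additive under connected sums. In dimension three, it is constant along a smooth path of characters on which the dimensions of the twisted cohomology groups are constant \cite{FL}.

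Let $X$ be closed and simply connected, and let $F\subset X$ be a surface representing $dy$ with $y$ primitive. It has a normal bundle \cite[Section 9.3]{FQ}. The first homology of its exterior $W$ is $\bZ/d$, generated by a meridian. If $\alpha_j$ sends the meridian to $e^{2\pi ij/d}$, then
\begin{equation}\label{E:rokhlin}
\sign_{\alpha_j}(W)=\sign(X)-2j(d-j)\,y\cdot y,\qquad 0<j<d,
\end{equation}
see \cite{Rokhlin} and \cite[Lemma 3.1]{CG78}. By \eqref{E:aps} this is a statement about the circle bundle $\partial W$, so it does not require smoothness.

\subsection{Involutions}
We need the following form of an observation of Conner and Floyd \cite{CF}.

\begin{lemma}\label{L:inv}
Let $\tau$ be a smooth involution of a manifold $\cO$, lifted to an involution of a vector bundle $\cE\to\cO$, and let $s$ be an equivariant smooth section with compact zero set. Suppose that $\tau$ fixes an odd number of zeros, and that at each of them the derivative of $s$ is an isomorphism between the $\tau$-invariant parts of $T\cO$ and $\cE$. Then $\dim\cO\le\rank\cE$.
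\end{lemma}

\begin{proof}
Suppose that $r=\dim\cO-\rank\cE>0$. At a fixed zero, the anti-invariant part of the derivative has a source of larger dimension than its target. We can therefore make it onto by a small equivariant perturbation which vanishes on the fixed point set. The section is then transverse to zero near the fixed point set. The action is free elsewhere, so a further small equivariant perturbation makes it transverse everywhere.

The zero set is now a closed $r$-manifold with an involution that has an odd number of fixed points. Remove invariant balls around them and pass to the quotient. We obtain a compact manifold whose boundary is an odd number of copies of $\mathbb{RP}^{r-1}$. If $w$ is the mod $2$ class of its double cover, then $w^{r-1}$ is non-zero on each copy and zero on the whole boundary. This is a contradiction.
\end{proof}

\subsection{Embedding theorems}
Formula \eqref{E:gs} is the case $x\cdot x\ge0$ of the following result.

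\begin{theorem}[\cite{LW90,LW93,LW97}]\label{T:LW}
Let $X$ be closed and simply connected. A class $x=dy$ with $y$ primitive is represented by a simple surface of genus $g$ if and only if $g\ge\varepsilon(x)$ and
\[
b_2(X)+2g\;\ge\;\max_{0\le j<d}\,\bigl|\sign(X)-2j(d-j)\,y\cdot y\bigr|.
\]
\end{theorem}

The condition $g\ge\varepsilon(x)$ is the topological Kervaire--Milnor congruence \cite[Section 10.2]{FQ}, and it holds for non-simple surfaces as well.

Write $\lambda$ for the equivariant intersection form on $\pi_2$, with the convention $\lambda(au,bv)=a\lambda(u,v)b^*$. We will use the sphere embedding theorem with dual spheres in the following form.

\begin{theorem}[{\cite[Theorem 5.1A]{FQ}, \cite{PRT}}]\label{T:spheres}
Suppose that $\pi_1(W)$ is polycyclic-by-finite and has no elements of order two. Let $f_1,\ldots,f_n,f'_1,\ldots,f'_n\in\pi_2(W)$ satisfy $\lambda(f_i,f_j)=\lambda(f'_i,f'_j)=0$ and $\lambda(f_i,f'_j)=\delta_{ij}$. Then the $f_i$ are represented by disjoint locally flat spheres with trivial normal bundles, and surgery on these spheres does not change $\pi_1(W)$.
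\end{theorem}

The absence of elements of order two ensures that the self-intersection numbers vanish along with $\lambda$.

\section{Flat connections on topological 4-manifolds}
In this section we prove Theorem A. Let $W$ be a $4$-manifold with non-empty connected boundary $Y$. Put $G=U(2)$, and give its Lie algebra $\fg$ the inner product $\langle a,b\rangle=-\Tr ab$.

\subsection{Lattice connections}
Choose a finite simplicial pair $(K,L)$ homotopy equivalent to $(W,Y)$, see \cite{KS}, and order its vertices. Let $Z$ be a simplicial $4$-chain with boundary in $L$ which represents the fundamental class. Let $T$ be a maximal tree of $K$ containing a maximal tree of $L$.

A \emph{lattice connection} $g$ assigns an element $g_{vw}=g_{wv}^{-1}\in G$ to each oriented edge. It is \emph{flat} if $g_{uv}g_{vw}g_{wu}=1$ on every triangle. Flat lattice connections equal to $1$ on $T$ are the same as representations $\pi_1(W)\to G$, and similarly for $L$ and $\pi_1(Y)$. If $g$ is close to being flat, its \emph{curvature} is the $2$-cochain
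\[
\kappa(g)(uvw)=\log\,(g_{uv}g_{vw}g_{wu})\in\fg,\qquad u<v<w.
\]

Fix a closed smooth submanifold $\cB\subset\Hom(\pi_1(Y),G)$. Let $\cU$ be the space of lattice connections on $K$ which equal $1$ on $T$ and whose restriction to $L$ lies in $\cB$. Let $\cK\subset\cU$ be the compact subset of flat connections. Write $C^i=C^i(K,L;\fg)$, with the standard inner product. Then $\cU$ is the product of $\cB$ with several copies of $G$, and
\begin{equation}\label{E:dimU}
\dim\cU=\dim\cB+\dim C^1-\dim C^0 .
\end{equation}
The curvature is a smooth map from a neighborhood of $\cK$ to $C^2$ with zero set $\cK$.

Each $g\in\cK$ defines a twisted coboundary $d_g$ on $C^*$, with cohomology $H^*(W,Y;\Ad g)$, and a quadratic form $q_g(c)=(c\cup c)[Z]$ on $C^2$. Both depend continuously on $g$. On cocycles, $q_g$ induces the twisted intersection form. The next lemma takes the place of the Chern--Weil formula for the energy of an instanton.

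\begin{lemma}\label{L:isotropic}
Suppose that a sequence $g_n\in\cU\setminus\cK$ converges to $g\in\cK$ and that $\kappa(g_n)/|\kappa(g_n)|$ converges to $c\in C^2$. Then $d_gc=0$ and $q_g(c)=0$.
\end{lemma}

\begin{proof}
We first turn a lattice connection $h$ of small curvature into an actual connection, using the construction of almost flat bundles in \cite{CGM}. Let $t_v$ be the barycentric coordinates on $K$, and put $\phi_v=t_v/(\sum t_w^2)^{1/2}$ and $u_v=\phi_v^2$. Consider the Hermitian matrix valued function $(\phi_v\phi_wh_{vw})$ on $K$, acting on $\bigoplus_v\bC^2$, where $h_{vv}=1$.

Fix a simplex and call its first vertex $0$. Conjugation by the constant block diagonal matrix with blocks $h_{0v}$ replaces $h_{vw}$ on this simplex by
\[
h_{0v}h_{vw}h_{w0}=\exp a_{vw},\qquad a_{0v}=0,\quad a_{vw}=\kappa(h)(0vw)\ \text{ for }\ 0<v<w .
\]
If $a=0$, our matrix is the projection onto the vectors $(\phi_v\xi)_v$, $\xi\in\bC^2$. For small curvature it therefore has two eigenvalues near $1$ and all the others near $0$. Let $P_h$ be the spectral projection for the former. Its image is a Hermitian bundle over $K$ with the connection $P_h\,d$, which is smooth on each simplex and depends smoothly on $h$. Denote its curvature by $F_h$.

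On our simplex, first order perturbation theory gives the orthonormal frame $\Psi=\bigl(\phi_v(1+\sum_wu_wa_{vw})\bigr)_v$, up to an error which is $O(|a|^2)$ together with its derivatives. In this frame the connection form is
\[
\Psi^*d\Psi=\sum_{v,w}a_{vw}\,u_v\,du_w+O(|a|^2)=\cW a+O(|a|^2).
\]
Here $\cW$ is the Whitney map from cochains to forms associated with the partition of unity $u_v$. It commutes with the differentials. If $\delta$ is the untwisted coboundary on the simplex, we get
\begin{equation}\label{E:curv}
F_h=\cW(\delta a)+O(|a|^2),\qquad \Ad(h_{0u})\,\kappa(h)(uvw)=\delta a\,(uvw)+O(|a|^2).
\end{equation}
In particular, $F_h$ vanishes on every simplex on which $h$ is flat.

Next we claim that $\int_Z\langle F_h\wedge F_h\rangle=0$ for $h\in\cU$ near $g$. Join $g$ to $h$ by a short path in $\cU$. The projections along the path define a connection over $[0,1]\times K$. All lattice connections in $\cU$ are flat on $L$, so over $[0,1]\times L$ the curvature is a multiple of $dt$ and its square vanishes. The claim follows from Stokes' theorem on $[0,1]\times Z$.

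Now put $h=g_n$ in \eqref{E:curv} and divide by $|\kappa(g_n)|$, noting that $|a|=O(|\kappa(g_n)|)$. In the flat trivialization of $\Ad g$ over a simplex, $c$ is a limit of coboundaries. Hence $d_gc=0$. Moreover $F_{g_n}/|\kappa(g_n)|$ converges to $\cW c$ on every simplex, so $\int_Z\langle\cW c\wedge\cW c\rangle=0$. The Whitney map induces the de Rham isomorphism on relative cohomology with local coefficients, and this isomorphism is multiplicative. The last integral is therefore $q_g(c)$.
\end{proof}

\subsection{A finite-dimensional moduli space}
For $g\in\cK$, let $b^\pm_g$ be the positive and negative indices of the intersection form on the real vector space $H^2(W,Y;\Ad g)$. Put
\begin{gather*}
\sigma_g=b_g^+-b_g^-,\qquad n(g)=\rank(d_g:C^2\to C^3)+b^-_g,\\
h(g)=\dim H^1(Y;\Ad g)-\dim H^0(Y;\Ad g).
\end{gather*}

\begin{lemma}\label{L:index}
For every $g\in\cK$,
\[
\dim C^1-\dim C^0-\dim C^2+n(g)=-\tfrac12\bigl(\chi(W)\dim\fg+\sigma_g+h(g)\bigr).
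\]
\end{lemma}

\begin{proof}
Write $h^i=\dim H^i(W;\Ad g)=\dim H^{4-i}(W,Y;\Ad g)$. Let $r$ be the nullity of the intersection form, so that $h^2=b_g^++b_g^-+r$. Since $H^0(W,Y;\Ad g)=0$, the left hand side equals
\[
h^3-h^2+b^-_g=h^3-\tfrac12\,(h^2+r+\sigma_g).
\]
The null space is the image of $H^1(Y;\Ad g)$ in $H^2(W,Y;\Ad g)$. The exact sequence of the pair therefore gives $r=h^0-h^1+h^3+h(g)$, and the formula follows.
\end{proof}

\begin{proposition}\label{P:model}
Suppose that $h(g)$ is constant on $\cK$. Then there are a neighborhood $\cO$ of $\cK$ in $\cU$ and a smooth subbundle $N\subset\cO\times C^2$ with the following properties.
\begin{enumerate}
\item For $g\in\cK$, the fiber $N_g$ has dimension $n(g)$, and $q_g$ is negative definite on $N_g\cap\ker d_g$.
\item The section $s=\kappa \bmod N$ of $\cE=(\cO\times C^2)/N$ has zero set $\cK$.
\item Near $g\in\cK$,
\[
\dim\cO-\rank\cE=\dim\cB-\tfrac12\bigl(4\chi(W)+\sigma_g+h(g)\bigr).
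\]
\end{enumerate}
If $\cB$ is invariant under conjugation $\tau$ by $\diag(1,-1)$, then $\cO$ and $N$ can be chosen $\tau$-invariant.
\end{proposition}

\begin{proof}
For $t>0$ consider the quadratic form $Q_{g,t}(c)=q_g(c)-t\,|d_gc|^2$ on $C^2$. A subspace on which it is negative definite meets $\ker d_g$ in a subspace of dimension at most $b_g^-$. So the negative index of $Q_{g,t}$ is at most $n(g)$. Conversely, take the sum of a maximal negative subspace of $\ker d_g$ and a complement to $\ker d_g$. The form $Q_{g,t}$ is negative definite on this sum for large $t$. Thus $n(g)$ is the maximum over $t$ of the negative index of $Q_{g,t}$, and hence is lower semicontinuous.

The same is true of the function $n'(g)$ defined by the opposite orientation of $W$. Reversing the orientation changes the sign of $\sigma_g$, so $n+n'$ is constant by Lemma \ref{L:index}. It follows that $n$ is locally constant.

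The sets on which the negative index of $Q_{g,t}$ equals $n(g)$ are therefore open. They increase with $t$ and cover the compact space $\cK$, so one of them is all of $\cK$. Fix such a $t$. The negative spectral subspaces of the forms $Q_{g,t}$ have locally constant dimension, and so form a $\tau$-invariant continuous vector bundle over $\cK$. Extend its projection to a neighborhood, approximate by a smooth function, average over $\tau$, and take the spectral projection for the eigenvalues near $1$. If the approximation is close enough, this gives a smooth subbundle $N$ with $Q_{g,t}$ negative definite on $N_g$ for all $g\in\cK$. This proves (1), and (3) follows from \eqref{E:dimU} and Lemma \ref{L:index}.

Suppose that (2) fails in every neighborhood of $\cK$. Then there are $g_n\notin\cK$ converging to some $g\in\cK$ with $\kappa(g_n)\in N_{g_n}$. A subsequence of $\kappa(g_n)/|\kappa(g_n)|$ converges to a unit vector $c\in N_g$. By Lemma \ref{L:isotropic}, $d_gc=0$ and $q_g(c)=0$, which contradicts (1).
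\end{proof}

\subsection{Counting reducibles}
The fixed points of $\tau$ in $\cK$ are the diagonal representations $\alpha_1\oplus\alpha_2$ of $\pi_1(W)$ whose restrictions lie in $\cB$.

\begin{theorem}\label{T:main}
Let $b_1(W)=b^+(W)=0$. Let $\cB\subset\Hom(\pi_1(Y),U(2))$ be a $\tau$-invariant closed submanifold on which $\dim H^1(Y;\Ad)-\dim H^0(Y;\Ad)$ has a constant value $h$, and whose fixed point set has dimension $2b_1(Y)$. Suppose that the number of diagonal representations $\alpha_1\oplus\alpha_2$ of $\pi_1(W)$ which restrict into $\cB$ is odd, and that $\rho_{\alpha_1\bar\alpha_2}(Y)$ has the same value $\rho$ for all of them. Then
\[
\rho\;\le\;2+2b_1(Y)+h/2-\dim\cB .
\]
\end{theorem}

\begin{proof}
The hypotheses give $b_3(W)=0$, and the intersection form of $W$ has nullity $b_1(Y)$. Hence
\begin{equation}\label{E:chi}
\chi(W)+\sign(W)=1+b_1(Y).
\end{equation}
Take the equivariant section $s$ of Proposition \ref{P:model}, and let $g=\alpha_1\oplus\alpha_2$ be a fixed zero. Then $\Ad g=\ft\oplus\bC_{\alpha_1\bar\alpha_2}$, where $\ft$ is the diagonal subalgebra, and these summands are the $(+1)$- and $(-1)$-eigenspaces of $\tau$. By \eqref{E:aps},
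\[
\sigma_g=2\sign(W)+2\sign_{\alpha_1\bar\alpha_2}(W)=4\sign(W)-2\rho .
\]
So near every fixed zero,
\begin{equation}\label{E:vdim}
\dim\cO-\rank\cE=\dim\cB-2-2b_1(Y)-h/2+\rho .
\end{equation}
Discard the components of $\cO$ on which the left hand side has another value. It remains to check the hypothesis of Lemma \ref{L:inv} on the derivative of $s$.

The number $n(g)$ is the sum of the corresponding numbers for the two summands of $\Ad g$. By property (1), these bound the dimensions of the two eigenspaces of $\tau$ on $N_g$, so equality holds for each. Lemma \ref{L:index} applies equally to the trivial local system $\ft$. Together with \eqref{E:chi}, it shows that the dimensions of the invariant parts of $T_g\cO$ and $\cE_g$ differ by
\[
2b_1(Y)-\bigl(\chi(W)+\sign(W)+b_1(Y)-1\bigr)=0 .
\]
An invariant tangent vector is a cochain $a\in C^1(K;\ft)$ which vanishes on $T$ and is closed on $L$. The derivative of $s$ sends it to $da \bmod N_g$. We have $q_g(da)=(a\cup da)[\partial Z]=0$. So if $da\in N_g$, then $da=0$ by property (1). In that case $a$ is a homomorphism $\pi_1(W)\to\ft$, and $a=0$ because $b_1(W)=0$.

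The derivative is thus injective on the invariant part, hence an isomorphism. By Lemma \ref{L:inv}, the number \eqref{E:vdim} is not positive.
\end{proof}

\begin{proof}[Proof of Theorem A]
The group $H_1(W)$ is finite, so $b_1(W)=0$. Let $J$ be the torus of characters of $\pi_1(Y)$ which are trivial on the torsion subgroup of $H_1(Y)$, and put
\[
\cB=\{\alpha\beta_1\oplus\beta_2\;|\;\beta_1,\beta_2\in J\}.
\]
It has dimension $2b_1(Y)$ and is fixed by $\tau$. The characters in $\alpha J$ are non-trivial, so by hypothesis
\[
h=2\,(b_1(Y)-1)+2\dim H^1(Y;\bC_\alpha)
\]
on all of $\cB$. The number of diagonal representations of $\pi_1(W)$ restricting into $\cB$ is the square of the index in the statement, which is odd. For each of them $\alpha_1\bar\alpha_2$ restricts to an element of $\alpha J$. The twisted cohomology has constant dimension on this connected set, so the $\rho$-invariant is constant there. Now apply Theorem \ref{T:main}.
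\end{proof}

\section{Surfaces in manifolds with $b^+=1$}
\begin{proof}[Proof of Theorem B]
By Theorem \ref{T:LW} and the remark after it, we only need to show that a surface $F$ of genus $g$ representing $x=dy$ satisfies
\begin{equation}\label{E:genus}
g\;\ge\;\lfloor d^2/4\rfloor\,y\cdot y-1 .
\end{equation}
This is clear if $d=1$ or $y\cdot y=0$, so assume otherwise. The intersection form of the exterior $W$ of $F$, modulo its null space, is that of the orthogonal complement of $x$. Hence $b^+(W)=0$ and $\sign(W)=\sign(X)-1$.

The boundary $Y$ is a circle bundle over $F$ with non-zero Euler number. So $b_1(Y)=2g$, and the fiber is a torsion class which generates $H_1(W)=\bZ/d$. For $0<j<d$, every character of $\pi_1(Y)$ which agrees with $\alpha_j$ on the torsion subgroup is non-trivial on the fiber. All of its twisted cohomology therefore vanishes. Theorem A applies, and with \eqref{E:aps} and \eqref{E:rokhlin} it gives
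\[
2j(d-j)\,y\cdot y-1=\rho_{\alpha_j}(Y)\;\le\;1+2g .
\]
Taking $j=\lfloor d/2\rfloor$ proves \eqref{E:genus}. In $\CP$ we have $y\cdot y=1$, and $\varepsilon(x)\le\lfloor d^2/4\rfloor-1$ for all $d\ge2$.
\end{proof}

\begin{example}
In degree $15$ in $\CP$, the characters of prime power order give $g\ge53$. The character $\alpha_7$, of order $15$, gives the sharp bound $g\ge55$. For comparison, the minimal genus of a smooth surface of this degree is $91$ by \cite{KM}.
\end{example}

\section{Spheres with non-abelian complements}
This section contains the proof of Theorem C. We start from a simple sphere for which the inequality of Theorem \ref{T:LW} is sharp, and enlarge the fundamental group of its exterior. This raises $b^+$ by some number $c$, but it creates $c+k$ positive directions in the homology twisted by the extremal character. The other characters have enough room to let us surger away $c+k$ hyperbolic planes.

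Fix $d$ and $k$ as in the theorem. Let $\Phi_d$ be the cyclotomic polynomial. Since $d$ is not a prime power, $\Phi_d(1)=1$.

\subsection{The fundamental group}
\begin{lemma}\label{L:group}
There is a group $\pi=\Gamma\rtimes\langle\mu\rangle$, with $\mu$ of order $d$ and $\Gamma$ finitely generated, torsion-free and nilpotent, such that
\begin{enumerate}
\item $\mu$ normally generates $\pi$;
\item $\dim H_1(\pi;\bC_\alpha)=k$ and $H_2(\pi;\bC_\alpha)=0$ for every faithful character $\alpha$ of $\pi/\Gamma$;
\item $\Gamma$ acts trivially in every unitary representation of $\pi$ in which $\mu$ has at most two eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ act on $V=\bQ(\zeta)^k$ as multiplication by $\zeta=e^{2\pi i/d}$, and let $\mathfrak f$ be the free rational Lie algebra on $V$. Write $\mathfrak f=\ker\Phi_d(\mu)\oplus R$ with $R$ invariant under $\mu$. Then $R\subset[\mathfrak f,\mathfrak f]$. Let $\mathfrak r$ be the ideal generated by $R$, and put $\mathfrak n=\mathfrak f/\mathfrak r$.

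We have $\Phi_d(\mu)=0$ on $\mathfrak n$. If $p$ is a prime factor of $d$, then $\mu^{d/p}$ is an automorphism of $\mathfrak n$ of order $p$ without non-zero fixed vectors. By Higman's theorem \cite{Higman}, a Lie ring with such an automorphism is nilpotent. Being finitely generated, $\mathfrak n$ is finite-dimensional. Its first homology is $V$. Its second homology $\mathfrak r/[\mathfrak f,\mathfrak r]$ is a quotient of $R$, so no primitive $d$-th root of unity is an eigenvalue of $\mu$ on it.

Let $\Gamma\subset\exp\mathfrak n$ be generated by the $\mu$-orbits of the exponentials of a basis. By Nomizu's theorem \cite{Nomizu}, $H_*(\Gamma;\bQ)=H_*(\mathfrak n)$ equivariantly, which proves (2). Each factor of the upper central series of $\Gamma$ is a lattice annihilated by $\Phi_d(\mu)$. Hence $1-\mu$ is invertible on it, which proves (1).

For (3), suppose inductively that one term of this series acts trivially, and let $\Lambda$ be the next factor. A non-trivial character of $\Lambda$ is not fixed by $\mu$, because $1-\mu$ is invertible. As $d$ is odd, this character has a neighborhood $U$ in $\Hom(\Lambda,U(1))$ with $U$, $\mu U$ and $\mu^2U$ disjoint. If $v$ lies in the spectral subspace of $U$, the vectors $v$, $\mu v$ and $\mu^2v$ are orthogonal. They are also linearly dependent, since $\mu$ satisfies a quadratic equation. Hence $v=0$. The spectral measure of $\Lambda$ is thus supported at the trivial character, and $\Lambda$ acts trivially.
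\end{proof}

\subsection{Positive matrices}
Call a Hermitian matrix over $\bR\pi$ \emph{positive} if there is an $\epsilon>0$ such that it is at least $\epsilon$ in every unitary representation of $\pi$. Equivalently, it takes a positive value in every state of the matrix algebra over the full $C^*$-algebra of $\pi$. The next lemma is a standard Positivstellensatz, see \cite{Ozawa}. We recall the proof.

\begin{lemma}\label{L:pos}
A positive matrix $H$ over $\bQ\pi$ has the form $\epsilon+BB^*$, where $\epsilon>0$ is rational and $B$ is a rectangular matrix over $\bQ\pi$.
\end{lemma}

\begin{proof}
The matrices $BB^*$ form a cone $C$, closed under sums and positive rational multiples. If $u$ has a single non-zero entry $\pm\gamma$ with $\gamma\in\pi$, then expanding $(1+u)(1+u)^*$ shows that $2+u+u^*\in C$. So $1$ is an order unit for $C$.

Choose a rational $\epsilon>0$ with $H\ge2\epsilon$ in all unitary representations. If $H-\epsilon\notin C$, the Hahn--Banach theorem gives a real-valued $\bQ$-linear functional $\varphi$ which is non-negative on $C$, with $\varphi(1)=1$ and $\varphi(H)\le\epsilon$. The GNS construction then produces a unitary representation and a unit vector $\xi$ with $\langle H\xi,\xi\rangle\le\epsilon$. This is a contradiction.
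\end{proof}

\subsection{The construction}
Put $D=(d^2-1)/4$ and $\alpha=\alpha_{(d-1)/2}$. This is a faithful character of $\langle\mu\rangle$, and we regard it as a character of $\pi$. Let $e\in\bR[\langle\mu\rangle]$ be the self-adjoint idempotent which is $1$ on $\alpha$ and $\bar\alpha$ and $0$ on all other characters.

The ring $\bR\pi$ is Noetherian \cite{Hall}. So there are $\gamma_1,\ldots,\gamma_l\in\pi$ such that the elements $(1-e)\gamma_r^{-1}$ generate, as a left ideal, the two-sided ideal $I$ generated by $1-e$. Put
\[
\Delta=\sum_{r=1}^l\gamma_r(1-e)\gamma_r^{-1}.
\]
This element is non-negative in every unitary representation, and $\langle\Delta\xi,\xi\rangle=0$ implies $I\xi=0$. The vectors annihilated by $I$ form a subrepresentation on which $e=1$. By Lemma \ref{L:group}(3), it is a sum of copies of $\alpha$ and $\bar\alpha$.

Present $\pi$ by adding $r_1$ generators and $r_2$ relations to $\langle\mu\,|\,\mu^d\rangle$, and put $c=r_2-r_1$. By Lemma \ref{L:group}(1), $c\ge0$. Put $n=c+k$, and only now choose an integer $m$ with $2m\ge nl$.

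\medskip\noindent\textbf{Step 1: a simple sphere.}
Let $X_0$ be the connected sum of $Dm$ copies of $\CP$, and let $y$ be the sum of $m$ of the standard generators. The class $dy$ is not characteristic, so by \eqref{E:gs} it is represented by a simple sphere $S$. Its exterior $W_0$ has $\pi_1(W_0)=\langle\mu\rangle$ and $\chi(W_0)=Dm$.

For $0<j<d$, the form on $H_2(W_0;\bC_{\alpha_j})$ is non-degenerate of rank $Dm$. By \eqref{E:rokhlin}, its positive index is $(D-j(d-j))m$. This is zero for $\alpha$ and $\bar\alpha$, and at least $2m$ for the other non-trivial characters. The untwisted form has positive index $Dm-1\ge2m$.

The module $\pi_2(W_0)\otimes\bR$ is the second homology of the universal cover, and it is the orthogonal sum of these forms, with conjugate characters counted once. We can therefore find elements $u_{ir}\in\pi_2(W_0)\otimes\bR$, for $1\le i\le n$ and $1\le r\le l$, which are pairwise orthogonal and satisfy
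\[
e\,u_{ir}=0,\qquad \lambda(u_{ir},u_{ir})=1-e .
\]

\medskip\noindent\textbf{Step 2: enlarging the group.}
Take the connected sum of $W_0$ with $r_1$ copies of $S^1\times S^3$, and do surgery on $r_2$ circles representing the relations. The result $W_1$ has the same boundary and signature as $W_0$, and
\[
\pi_1(W_1)=\pi,\qquad \chi(W_1)=Dm+2c .
\]
By general position, the $u_{ir}$ define classes in $W_1$ with the same intersection numbers.

The boundary is acyclic with coefficients in $\bC_\alpha$. By Lemma \ref{L:group}(2) and duality, the first and third $\alpha$-twisted homology groups of $W_1$ have dimension $k$. So the form on $H_2(W_1;\bC_\alpha)$ is non-degenerate of rank $Dm+2c+2k$. By \eqref{E:aps} its signature is that of $W_0$, namely $-Dm$. Its positive index is therefore $c+k=n$.

Since $H_2(\pi;\bC_\alpha)=0$ and $\alpha:\bR\pi\to\bC$ is onto, the map $\pi_2(W_1)\otimes\bR\to H_2(W_1;\bC_\alpha)$ is onto. Choose $v_1,\ldots,v_n\in\pi_2(W_1)\otimes\bR$ whose intersection matrix $M$ has $\alpha(M)$ positive definite. Then $\bar\alpha(M)$ is positive definite too. Replacing $v_i$ by $v_i-\sum_{j,r}\lambda(v_i,u_{jr})\,u_{jr}$ does not change $\alpha(M)$, so we may assume that the $v_i$ are orthogonal to all $u_{jr}$.

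\medskip\noindent\textbf{Step 3: a positive matrix.}
For $t\in\bR$, the classes $w_i=v_i+t\sum_r\gamma_ru_{ir}$ have intersection matrix $M+t^2\Delta\cdot1$. A state which vanishes on $\Delta\cdot1$ is a vector state in a sum of copies of $\alpha$ and $\bar\alpha$, so it is positive on $M$. The space of states is compact, so $M+t^2\Delta\cdot1$ is positive for large $t$.

Positivity is preserved by small changes of the finitely many real coefficients involved. We may therefore take $w_i\in\pi_2(W_1)\otimes\bQ$. Apply Lemma \ref{L:pos}, multiply the $w_i$ by an integer to clear all denominators, and write the resulting positive integer multiple of the identity as $1$ plus a sum of squares. We obtain $w_i\in\pi_2(W_1)$ with intersection matrix $1+BB^*$, where $B$ has entries in $\bZ\pi$.

\medskip\noindent\textbf{Step 4: surgery.}
Blow up $W_1$ once for each column of $B$, and $2n+1$ more times. Call the exceptional classes $E_s$, $E'_i$, $E''_i$ and $E$. The classes $z_i=w_i+\sum_sB_{is}E_s$ satisfy $\lambda(z_i,z_j)=\delta_{ij}$. Hence $f_i=z_i+E'_i$ and $f'_i=z_i+E''_i$ satisfy the hypotheses of Theorem \ref{T:spheres}. Do surgery on the $n$ spheres it provides, and call the result $W_2$. Then $\pi_1(W_2)=\pi$.

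Glue the normal disk bundle of $S$ to $W_2$ to obtain a closed manifold $X$. It is simply connected by Lemma \ref{L:group}(1). The sphere $S\subset X$ has square $d^2m$. Its class $x$ has divisibility $d$, since $H_1(W_2)=\bZ/d$. Step 2 raised $b^+$ of the closed manifold by $c$, the blow-ups did not change it, and the surgeries lowered it by $n$. Thus
\[
b^+(X)=Dm+c-n=Dm-k,
\]
and \eqref{E:gs} gives $g_s(x)=k$.

Finally, $X$ is bordant to a smooth manifold, so $\ks(X)=0$. Its intersection form is odd and indefinite, because it contains the classes $E$ and $x$. By Freedman's classification \cite[Section 10.1]{FQ}, $X$ is homeomorphic to a connected sum of copies of $\CP$ and $\CPb$. This proves Theorem C. \qed

\section{Connected sums of lens spaces}
In this section we prove Theorem D. Let $Y=L_1\#\cdots\#L_n$ be a connected sum of lens spaces. Suppose that $Y$ bounds a rational homology ball $W$ with $H_1(Y)\to H_1(W)$ onto.

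We write the group of characters of $\pi_1(Y)$ additively as $H=H_1\oplus\cdots\oplus H_n$, where $H_i\cong\bZ/p_i$ is the group of characters of $\pi_1(L_i)$. This sum is orthogonal for the linking form $\lk$. The characters which extend over $W$ do so uniquely, and they form a subgroup $A$ with $A=A^\perp$.

The \emph{support} of $a\in H$ is the set of $i$ with $a_i\ne0$. Call a non-zero $a\in A$ \emph{indecomposable} if $\sum_{i\in S}a_i\notin A$ for every non-empty proper subset $S$ of its support. The indecomposable elements generate $A$.

\subsection{The characters that extend}
\begin{proposition}\label{P:support}
If $a\in A$ is indecomposable and its support has $s$ elements, then $|\rho_a(Y)|\le2-s$.
\end{proposition}

\begin{proof}
Assume that $1$ lies in the support. Let $\cB$ consist of the representations of the free product $\pi_1(Y)$ which equal $\diag(a_1,1)$ on the first factor and are conjugate to $\diag(a_i,1)$ on the $i$-th factor. This is a product of $s-1$ two-spheres.

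Since the factors are finite, an $\Ad$-valued cocycle on $\pi_1(Y)$ is the same as a coboundary on each factor. The space of cocycles thus has dimension $2s$, and $h=2s-4$ on all of $\cB$.

The fixed points of $\tau$ in $\cB$ correspond to the subsets $S$ of the support containing $1$. The first diagonal entry of such a representation is $\sum_{i\in S}a_i$. Since $a$ is indecomposable, only $\diag(a,1)$ extends to a diagonal representation of $\pi_1(W)$. Theorem \ref{T:main} gives
\[
\rho_a(Y)\le2+(s-2)-(2s-2)=2-s .
\]
The same argument applies to $-W$.
\end{proof}

\begin{lemma}\label{L:blocks}
The set $\{1,\ldots,n\}$ is a disjoint union of blocks $P$ of size one or two such that $A=\bigoplus_PA_P$, with $A_P\subset H_P=\bigoplus_{i\in P}H_i$.
\end{lemma}

\begin{proof}
By Proposition \ref{P:support}, indecomposable elements have support of size at most two. It is enough to rule out indecomposable elements $a$ and $b$ with supports $\{i,j\}$ and $\{i,k\}$, where $i,j,k$ are distinct.

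Suppose they exist. If $a_i\ne b_i$, then $a-b$ has support of size three, so one of its three components lies in $A$. This component is not $a_j$ or $-b_k$. Hence $a_i-b_i\in A$ in every case, and $b'=a_i+b_k$ lies in $A$.

Let $c\in A$ have support of size at most two. If $c_i=0$, then $\lk(a_i,c)=0$. Otherwise $c_j=0$ or $c_k=0$, and $\lk(a_i,c)$ equals $\lk(a,c)$ or $\lk(b',c)$, which vanish. Therefore $a_i\in A^\perp=A$, contrary to the choice of $a$.
\end{proof}

\subsection{Pairing the summands}
The next lemma is due to Atiyah and Bott \cite{AB}. In dimension three it has a short proof.

\begin{lemma}\label{L:AB}
If an isomorphism between the fundamental groups of two lens spaces matches the $\rho$-invariants of all characters, then the lens spaces are orientation-preservingly homeomorphic.
\end{lemma}

\begin{proof}
Identify both groups with the $p$-th roots of unity $z$, acting on $S^3$ with weights $(a,b)$ and $(a',b')$. By \cite[Proposition 2.12]{APS2}, the $\rho$-invariants of the first lens space are, up to a universal sign,
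\[
\frac1p\,\sum_{z\ne1}\,\frac{(z^a+1)(z^b+1)}{(z^a-1)(z^b-1)}\,(\alpha(z)-1).
\]
By Fourier inversion, the fraction in this sum agrees with the one for $(a',b')$ at every $z\ne1$. Clearing denominators gives
\[
(z^a+z^b)(1+z^{a'+b'})=(z^{a'}+z^{b'})(1+z^{a+b}),
\]
which also holds at $z=1$. So the multisets $\{a,b,a+a'+b',b+a'+b'\}$ and $\{a',b',a'+a+b,b'+a+b\}$ agree mod $p$. In particular $a\in\{a',b'\}$ or $b\in\{-a',-b'\}$.

Interchanging the weights in a pair, or negating both, changes neither the oriented lens space nor the fraction. We may therefore assume that $a=a'$. Then $\{b,2a+b'\}=\{b',2a+b\}$. Either $b=b'$, or $2a=0$; in the second case $p=2$, and again $b=b'$.
\end{proof}

\begin{proposition}\label{P:pairs}
Suppose that $H_1(Y)\to H_1(W)$ is a split surjection. Then every block is a pair $\{i,j\}$, and $L_j\cong-L_i$.
\end{proposition}

\begin{proof}
The subgroup $A$ is a direct summand of $H$, so $A_P$ is a direct summand of $H_P$. It is its own annihilator in $H_P$, so $H_P/A_P$ is dual to $A_P$. Hence $H_P\cong A_P\oplus A_P$. A non-trivial cyclic group does not have this form. So $P=\{i,j\}$, $p_i=p_j=p$, and $A_P$ is cyclic of order $p$.

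Let $a_i+a_j$ generate $A_P$. Modulo each prime factor of $p$, one of its components is a unit. Since $\lk(a_i,a_i)+\lk(a_j,a_j)=0$, so is the other. Thus $A_P$ is the graph of an isomorphism $H_i\to H_j$, and each non-zero $b\in A_P$ is indecomposable with support $P$. By Proposition \ref{P:support},
\[
\rho_{b_i}(L_i)+\rho_{b_j}(L_j)=\rho_b(Y)=0 .
\]
Now apply Lemma \ref{L:AB} to $-L_i$ and $L_j$.
\end{proof}

\begin{proof}[Proof of Theorem D]
(1) Given a homology cobordism from $Y_0$ to $Y_1$, remove a tubular neighborhood of an arc joining the two ends. The result is a rational homology ball $W$ with boundary $Y=Y_1\#-Y_0$. Each of $H_1(Y_0)$ and $H_1(Y_1)$ maps isomorphically onto $H_1(W)$, so Proposition \ref{P:pairs} applies. A non-trivial character of $\pi_1(W)$ is non-trivial on both ends, so each block contains one summand from each. Therefore $Y_0\cong Y_1$. The converse is clear.

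(2) A locally flat embedding of $Y$ splits $S^4$ into rational homology balls $W$ and $W'$, with $H_1(Y)=H_1(W)\oplus H_1(W')$. By Proposition \ref{P:pairs}, $Y=Z\#-Z$. Moreover $H=A\oplus A'$, and the linking form vanishes on both summands.

Suppose that some $H_i$ has a non-trivial $2$-primary part, generated by an element $c$ of order $2^r$. Write $c=a+a'$ with $a\in A$ and $a'\in A'$. Then $\lk(c,c)=2\lk(a,a')$ has order at most $2^{r-1}$. But it has order $2^r$, since the form is non-degenerate on $H_i$. So all $p_i$ are odd.

Conversely, a punctured lens space of odd order embeds smoothly in $S^4$ by Zeeman \cite{Zeeman}. Hence so does the punctured $Z$, and the boundary of its tubular neighborhood is $Z\#-Z$.
\end{proof}

\end{document}
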